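\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}

\begin{document}

\title[Surgery on Poincar\'e--Einstein manifolds]{Surgery on Poincar\'e--Einstein manifolds and the bottom of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a handle of any index between $1$ and $n-1$ can be attached to a nondegenerate Poincar\'e--Einstein manifold of dimension $n+1\ge4$. As an application, for $n\ge4$ we determine which compact manifolds $\overline M^{n+1}$ carry a Poincar\'e--Einstein metric without $L^2$-eigenvalues: they are exactly those whose boundary is connected and carries the whole fundamental group. In dimension four, every $2$-handlebody has such a metric, so every closed orientable $3$-manifold bounds a Poincar\'e--Einstein manifold. If all handles have index at most $n-2$, the conformal infinity can be taken of positive Yamabe type, and the Cheeger constant is then $n$. Finally, Lee asked for a necessary and sufficient condition on the conformal infinity for the absence of $L^2$-eigenvalues. We show that no such condition exists for any $n\geq3$, even when the topology of the filling is fixed.
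\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be the interior of a compact connected smooth manifold $\overline M^{n+1}$ with boundary $\Sigma^n\neq\emptyset$, and let $r$ be a defining function for $\Sigma$. We assume $n\ge3$ throughout. A metric $g_+$ on $M$ is conformally compact (CC) when $r^2g_+$ is the restriction of a metric on $\overline M$. The conformal class $[g_+]_\infty$ induced on $\Sigma$ is its conformal infinity. A CC metric with
\[
\Ric_{g_+}=-ng_+
\]
is called Poincar\'e--Einstein (PE). Our PE metrics have a $C^{3,\alpha}$ compactification and a smooth conformal infinity. The basic example is the hyperbolic space $\Hyp^{n+1}$.

Graham--Lee \cite{GL} showed that every conformal class near the round one bounds a PE metric on the ball, and Biquard \cite{Bi} and Lee \cite{Lee06} extended this to perturbations of other PE metrics. New topological types have come mainly from hyperbolic quotients, from symmetric or K\"ahler ans\"atze, from Dehn filling \cite{Cr}, and from the boundary connected sums of Mazzeo--Pacard \cite{MP}. In the other direction, Witten--Yau \cite{WY} and Cai--Galloway \cite{CG} found a topological obstruction. If $[g_+]_\infty$ has non-negative Yamabe constant, then
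\begin{equation}\label{Top}
\Sigma\text{ is connected and }\pi_1(\Sigma)\to\pi_1(\overline M)\text{ is onto.}
\end{equation}
The purpose of this paper is to prove an existence theorem that matches this obstruction.

\subsection{Discussion of Main Results}

Following P\'erez-Ayala--Tyrrell \cite{PT}, we write
\[
\lambda_{1,2}(M)=\inf_{v\in C_c^\infty(M)\setminus\{0\}}\frac{\int_M|\nabla v|^2}{\int_Mv^2},\qquad \Ch(M)=\inf_{\Omega\Subset M}\frac{A(\partial\Omega)}{V(\Omega)}
\]
for the bottom of the spectrum and the Cheeger constant. By work of Mazzeo \cite{Maz}, a PE manifold has $\lambda_{1,2}(M)\le n^2/4$, with equality exactly when there are no $L^2$-eigenvalues. Lee \cite{Lee95} proved that equality holds if $[g_+]_\infty$ has non-negative Yamabe constant. The converse fails, and he raised two questions:
\begin{enumerate}
\item Is there a condition on the conformal infinity that is equivalent to $\lambda_{1,2}(M)=n^2/4$?
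\item Which property of $g_+$ detects the sign of the Yamabe constant of $[g_+]_\infty$?
\end{enumerate}
The second was answered by Guillarmou--Qing \cite{GQ} in terms of scattering poles. It was also answered by Hijazi--Montiel--Raulot \cite{HMR}, who showed that the Yamabe constant is non-negative if and only if $\Ch(M)=n$. The first is listed as open in \cite{PT}, where non-Einstein examples are used to test these theorems and that of Witten--Yau. Recent examples of negative Yamabe type with $\lambda_{1,2}(M)=n^2/4$ appear in \cite{Jin}.

We address question (1) at two levels, that of smooth manifolds and that of conformal classes. At the first level there is a simple criterion.

\begin{theorem}\label{Main}
Assume $n\ge4$. The following are equivalent:
\begin{enumerate}
\item $M$ carries a PE metric with $\lambda_{1,2}(M)=n^2/4$;
\item $M$ carries a CC metric with $\Ric_{g_+}+ng_+\ge0$ and $\lambda_{1,2}(M)>n-1$;
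\item $\overline M$ satisfies \eqref{Top}.
\end{enumerate}
\end{theorem}

The implication $(2)\Rightarrow(3)$ is essentially due to X.~Wang \cite{Wang} and Li--Wang \cite{LW}, and it holds for $n=3$ as well. The new part is $(3)\Rightarrow(1)$. For instance, every closed simply connected manifold of dimension at least five carries a PE metric once a ball is removed. This implication comes from the next result, which includes dimension four.

\begin{theorem}\label{Handlebodies}
Suppose that $\overline M^{n+1}$ is built from handles of index at most $n-1$. Then $M$ carries a PE metric with $\lambda_{1,2}(M)=n^2/4$. If all indices are at most $n-2$, the metric can be chosen with conformal infinity of positive Yamabe type, and hence with $\Ch(M)=n$.
\end{theorem}

\begin{corollary}\label{Boundaries}
A closed connected orientable manifold $\Sigma^n$ is the boundary of a PE manifold with $\lambda_{1,2}=n^2/4$ if and only if it bounds a compact orientable manifold. In particular, this holds for every closed connected orientable $3$-manifold.
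\end{corollary}

These statements do not prescribe the conformal class. Some such limitation is necessary, by the non-existence theorem of Gursky--Han \cite{GH}. We also leave open whether \eqref{Top} alone is sufficient when $n=3$.

\subsubsection{Surgery on Poincar\'e--Einstein Manifolds}

Let $L=\nabla^*\nabla-2\mathring R$ act on symmetric two-tensors, where $(\mathring Rh)_{ij}=R_{ikjl}h^{kl}$ and $\mathring Rg=\Ric$.

\begin{definition}
A PE manifold is \emph{nondegenerate} if $L$ has no $L^2$-kernel. It is \emph{subcritical} if, for some $c>0$ and all $v\in C_c^\infty(M)$,
\begin{equation}\label{Hardy}
\E(v):=\int_M\Big(|\nabla v|^2-\frac{n^2}{4}v^2\Big)\ge c\int_Mr\,(|\nabla v|^2+v^2).
\end{equation}
\end{definition}

A subcritical manifold has $\lambda_{1,2}(M)=n^2/4$. Our main tool is an Einstein counterpart of the surgery theorem of Gromov--Lawson \cite{GrL} and Schoen--Yau \cite{SY}. Unlike that theorem, it allows codimension two.

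\begin{theorem}\label{Surgery}
Let $(M^{n+1},g_+)$ be a nondegenerate PE manifold. Let $\overline M{}'$ be obtained from $\overline M$ by attaching a handle of index $m$, $1\le m\le n-1$, along any framed sphere $S\subset\Sigma$. Then $M'$ carries a nondegenerate PE metric $g_+'$ whose conformal infinity equals $[g_+]_\infty$ outside any given neighborhood of $S$. Moreover, it can be chosen so that:
\begin{enumerate}
\item if $g_+$ is subcritical, then so is $g_+'$;
\item if $m\le n-2$ and $[g_+]_\infty$ is of positive Yamabe type, then so is $[g_+']_\infty$.
\end{enumerate}
\end{theorem}

For $m=1$, the existence statement goes back to Mazzeo--Pacard \cite{MP}, and the handle is almost hyperbolic. For $m\ge2$ our handle is far from hyperbolic. We let it pass slowly through a family of Einstein metrics on $\R^{n-m+1}\times F_\kappa^m$, where $F_\kappa$ has constant curvature $-\kappa$ and $\kappa$ decreases from $1$ to $0$. At $\kappa=1$ the metric is hyperbolic and can be joined to $g_+$. At $\kappa=0$ the handle can be closed with a very large disc.

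Metrics of this warped form are well known; see for instance \cite{Bo}. For $m=n-1$, single members of the family are used in the gluing constructions of Anderson \cite{An} and Bamler \cite{Ba} ($\kappa=0$) and of Fine--Premoselli \cite{FP} ($\kappa>1$). The slow variation of $\kappa$ is modeled on the necks that Ammann--Dahl--Humbert \cite{ADH} introduced for the Yamabe invariant. The key new fact is Proposition \ref{Liouville}: for every $m$ and every $\kappa\in[0,1]$, the operator $L$ has no kernel that decays in the first factor and is bounded along the second.

\subsubsection{Two Fillings with Different Spectra}

The same analysis gives fillings of prescribed conformal classes with a short circle, whatever their Yamabe type.

\begin{theorem}\label{Circle}
Let $(\Sigma^n,\hat g)$ be a closed connected manifold with a free isometric circle action. For all large $j$, the quotient $(\Sigma/\Z_j,[\hat g])$ is the conformal infinity of a PE metric with $\lambda_{1,2}=n^2/4$ on the associated disc bundle over $\Sigma/\Sph^1$.
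\end{theorem}

We use it to show that, at the level of conformal classes, the answer to Lee's first question is negative.

\begin{theorem}\label{TwoFillings}
For every $n\ge3$ there are two PE metrics on $\R^2\times T^{n-1}$ with conformally diffeomorphic conformal infinities, one with $\lambda_{1,2}=n^2/4$ and the other with $\lambda_{1,2}<n^2/4$.
\end{theorem}

\subsection{Organization of the Paper}
Section \ref{Prelim} contains a maximum principle and a perturbation result. In Section \ref{Models} we study the model metrics, and in Section \ref{Gluing} we prove Theorem \ref{Surgery}. The topological consequences are derived in Section \ref{Topology}. Theorems \ref{Circle} and \ref{TwoFillings} are proved in Section \ref{Examples}. Two routine facts on ordinary differential equations are placed in the Appendix.

\section{Preliminaries}\label{Prelim}

Fix $\alpha\in(0,1/2)$. For a positive weight $\omega$, we set $\|h\|_{C^{l,\alpha}_s}=\|\omega^{-s}h\|_{C^{l,\alpha}}$, where H\"older norms are taken on unit balls of the complete metric. We write $h=O_\infty(r^s)$ if $h$ and all its covariant derivatives have norm $O(r^s)$.

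Call a metric $g$ on $M$ \emph{tame} if $g=g'+O_\infty(r^{5/2})$, where $r^2g'$ is a smooth metric on $\overline M$ and $|\Ric_{g'}+ng'|_{g'}=O(r^2)$. A tame metric is asymptotically hyperbolic and has a $C^{2,1/2}$ compactification. We use two known results.

\begin{itemize}
\item[(F1)] (Lee \cite[Theorem C and Proposition D]{Lee06}.) For a tame metric, $L$ has no indicial root in $(0,n)$. For $\omega=r$ and $0<s<n$, the map $L:C^{2,\alpha}_s\to C^{0,\alpha}_s$ is Fredholm of index zero, and its kernel is the $L^2$-kernel.
\item[(F2)] (Chru\'sciel--Delay--Lee--Skinner \cite{CDLS}.) Let $g$ satisfy $\Ric_g=-ng$ and have a $C^2$ compactification with smooth conformal infinity. After a collar diffeomorphism,
\begin{equation}\label{NormalForm}
g=r^{-2}(dr^2+g_r),\qquad g_r=\hat g+O(r^2),
\end{equation}
where $g_r$ is a smooth function of $r$ and $r^n\log r$. The logarithm is absent for odd $n$. In particular, $g$ is then tame and PE in our sense.
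\end{itemize}

Let $\Lambda$ denote the largest eigenvalue of $\mathring R$ at a point. If $Lh=0$, Kato's inequality gives
\begin{equation}\label{Kato}
\Delta|h|\ge-2\Lambda|h|\quad\text{where }h\ne0.
\end{equation}
Equality on an open set forces $h/|h|$ to be parallel there, with $\mathring Rh=\Lambda h$. A smooth function $\varphi>0$ is a \emph{strict barrier} on a closed set $U$ if, on $U$, $|\nabla\log\varphi|$ is bounded and $-\Delta\varphi\ge(2\Lambda+c)\varphi$ for some $c>0$.

\begin{lemma}\label{MaxPrinciple}
Let $\varphi$ be a strict barrier on a closed subset $U$ of a complete Einstein manifold. If $Lh=0$ and $|h|/\varphi$ is bounded on $U$, then $\sup_U|h|/\varphi=\sup_{\partial U}|h|/\varphi$. If $\partial U=\emptyset$, then $h=0$ on $U$.
\end{lemma}

\begin{proof}
By \eqref{Kato}, $v=|h|/\varphi$ satisfies $\Delta v+2\langle\nabla\log\varphi,\nabla v\rangle\ge cv$ where it is positive. If the conclusion fails, the Omori--Yau principle gives interior points along which $v\to\sup_Uv>0$, $|\nabla v|\to0$ and $\limsup\Delta v\le0$. This contradicts the inequality.
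\end{proof}

We say that a triple $(N,g,\omega)$ has the \emph{Liouville property} if $Lh=0$ and $|h|\le C\omega^{3/2}$ imply $h=0$. An example is the upper half-space model of $\Hyp^{n+1}$, with the height as $\omega$. Indeed, there $\Lambda=1$, and $\omega^{3/2}$ is a strict barrier because
\begin{equation}\label{NineFourths}
\tfrac32\big(n-\tfrac32\big)\ge\tfrac94>2.
\end{equation}

\begin{proposition}\label{Perturb}
Let $(M_j,g_j)$ be tame, and let $\omega_j:M_j\to(0,1]$ be smooth weights, each comparable to a defining function. Assume that:
\begin{enumerate}
\item[(a)] the injectivity radii are bounded below, and the curvature of $g_j$, the form $d\log\omega_j$ and each of their covariant derivatives are bounded, uniformly in $j$;
\item[(b)] $E_j=\Ric_{g_j}+ng_j$ tends to zero in $C^{0,\alpha}_{3/2}$;
\item[(c)] for any points $p_j\in M_j$, every smooth pointed subsequential limit of \linebreak$(M_j,g_j,\omega_j/\omega_j(p_j),p_j)$ has the Liouville property.
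\end{enumerate}
Then, for large $j$, there is a tame nondegenerate Einstein metric $g_j+h_j$ with the same conformal infinity as $g_j$, and $\|h_j\|_{C^{2,\alpha}_{3/2}}\to0$. By \textup{(F2)}, it is PE after a diffeomorphism.
\end{proposition}

\begin{proof}
We first claim that $\|h\|_{C^{2,\alpha}_{3/2}}\le C\|Lh\|_{C^{0,\alpha}_{3/2}}$ for large $j$, with $C$ independent of $j$. If not, Schauder estimates give a subsequence and tensors $h_j$ with $\sup\omega_j^{-3/2}|h_j|=1$ and $Lh_j\to0$ in $C^{0,\alpha}_{3/2}$. Choose $p_j$ where $\omega_j^{-3/2}|h_j|\ge1/2$. By (a), a subsequence of $\omega_j(p_j)^{-3/2}h_j$ converges to a nonzero tensor that violates (c). This proves the claim, and by (F1) the operators $L$ have uniformly bounded inverses.

We drop the index $j$. Let $\beta_g=\delta_g+\frac12d\tr_g$ be the Bianchi operator, and consider
\[
\mathcal Q(h)=\Ric_{g+h}+n(g+h)+\delta^*_{g+h}\beta_gh=E+\tfrac12Lh+E*h+q(h).
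\]
Here $E*h$ is an algebraic bilinear term and $q$ is the quadratic remainder. By (a) and $\omega\le1$, for small $h,h'$ we have
\[
\|q(h)-q(h')\|_{C^{0,\alpha}_{3/2}}\le C\big(\|h\|_{C^{2,\alpha}_{3/2}}+\|h'\|_{C^{2,\alpha}_{3/2}}\big)\|h-h'\|_{C^{2,\alpha}_{3/2}}.
\]
The contraction principle gives a solution of $\mathcal Q(h)=0$ with $\|h\|_{C^{2,\alpha}_{3/2}}\le C\|E\|_{C^{0,\alpha}_{3/2}}$. Elliptic regularity gives $h=O_\infty(r^{3/2})$. Applying $\beta_{g+h}$ to the equation yields $(\nabla^*\nabla-\Ric)\beta_gh=0$ in the metric $g+h$. This metric has negative Ricci curvature and $\beta_gh$ decays, so $\beta_gh=0$ by the maximum principle, as in \cite{GL,Bi}. Thus $g+h$ is Einstein.

It remains to check tameness and nondegeneracy. We have $E=E_0+O_\infty(r^{5/2})$, where $E_0$ is a smooth two-tensor on $\overline M$. Since $2$ is not an indicial root, there is a smooth two-tensor $h_0$ on $\overline M$ with $Lh_0+2E_0=O_\infty(r^{5/2})$. As $E*h+q(h)=O_\infty(r^3)$, we get $L(h-h_0)=O_\infty(r^{5/2})$. By (F1), $L$ is invertible at both weights $3/2$ and $5/2$. Hence $h-h_0=O_\infty(r^{5/2})$, and $g+h$ is tame. Finally, $L_{g+h}$ is a small perturbation of $L_g$ at weight $3/2$, so it is injective there. By (F1) it has no $L^2$-kernel.
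\end{proof}

\section{The Model Metrics}\label{Models}

Write $n=k+m$ with $k,m\ge1$. For $\kappa\in[0,1]$, let $F_\kappa$ be the simply connected space form of dimension $m$ and curvature $-\kappa$. When $m=1$ we use only $\kappa=1$, with $F_1=\R$. On $\R^{k+1}\times F_\kappa$ consider
\begin{equation}\label{Model}
g_\kappa=dt^2+a(t)^2g_{\Sph^k}+b(t)^2g_{F_\kappa},\qquad a(0)=b'(0)=0,\quad a'(0)=b(0)=1.
\end{equation}
Put $x=a'/a$, $y=b'/b$, $V=a^kb^m$ and $H=V'/V=kx+my$. The equation $\Ric=-ng$ reads
\begin{equation}\label{ODE}
x'+Hx=n+\frac{k-1}{a^2},\qquad y'+Hy=n-\frac{(m-1)\kappa}{b^2},\qquad H'+kx^2+my^2=n.
\end{equation}
For $\kappa=1$ the solution is $a=\sinh t$, $b=\cosh t$, which gives $\Hyp^{n+1}$.

\begin{lemma}\label{Existence}
The solution exists for all $t\geq0$ and is smooth in $(t,\kappa)$. It satisfies $x>y>0$ for $t>0$, and
\begin{equation}\label{Expansion}
a=e^t\big(a_0+a_2e^{-2t}+O(e^{-5t/2})\big),\qquad b=e^t\big(b_0+b_2e^{-2t}+O(e^{-5t/2})\big).
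\end{equation}
The coefficients are smooth in $\kappa$, $a_0$ and $b_0$ are positive, and the remainder estimates hold for all derivatives in $t$ and $\kappa$.
\end{lemma}

\begin{proof}
Local existence is shown in Appendix \ref{Local}. By \eqref{ODE}, $(Vy)'\ge(k+1)V$ as long as $b\ge1$, and $(V(x-y))'\ge0$. Hence $x>y>0$ and $b$ increases. From $H'\le n-H^2/n$ we get $H\le n\coth t$. So $x$ and $y$ stay bounded for large $t$, and the solution is global.

Since $y'\ge k+1-Hy$, both $a$ and $b$ grow exponentially. The first two equations then give $\liminf x\ge1$ and $\liminf y\ge1$. As $\limsup H\le n$, both $x$ and $y$ tend to $1$. The expansion now follows from Appendix \ref{Sink}.
\end{proof}

The curvature operator of $g_\kappa$ is diagonal in an adapted orthonormal frame. Let the labels $t$, $S$ and $F$ refer to the three summands in \eqref{Model}. The sectional curvatures are
\[
K_{tS}=-x'-x^2,\qquad K_{tF}=-y'-y^2,\qquad K_{SF}=-xy,
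\]
\[
K_{SS}=a^{-2}-x^2,\qquad K_{FF}=-\kappa b^{-2}-y^2.
\]
If $k=1$ or $m=1$, we take the last two formulas as definitions. Set $W_{**}=K_{**}+1$ and
\[
P=W_{tS},\qquad Q=W_{SS},\qquad w=W_{FF}=1-\kappa b^{-2}-y^2.
\]
The Einstein condition says that
\begin{equation}\label{Traces}
\begin{gathered}
mW_{tF}=-kP,\qquad mW_{SF}=-P-(k-1)Q,\\ m(m-1)w=2kP+k(k-1)Q.
\end{gathered}
\end{equation}

\begin{lemma}\label{Curvature}
We have $P,Q\ge0$, $0\le w\le1$, $\kappa a^2\le b^2$, and
\begin{equation}\label{LambdaBound}
2\Lambda\le2+(m-1)(m+2)w.
\end{equation}
\end{lemma}

\begin{proof}
All claims are clear for $\kappa=1$, so let $\kappa<1$ and $m\ge2$. Differentiation gives
\[
K_{SS}'=2x(K_{tS}-K_{SS}),\qquad K_{SF}'=y(K_{tS}-K_{SF})+x(K_{tF}-K_{SF}).
\]
By \eqref{Traces}, these become
\[
Q'=2xP-2xQ,\qquad P'=(k-1)(x-y)Q-\big((k-1)x+(m+1)y\big)P.
\]
At $t=0$ we have $P=Q$ by smoothness, and this value is positive because $w(0)=1-\kappa$. The off-diagonal coefficients of the system are non-negative, so $P$ and $Q$ remain positive. Thus $w>0$ and $W_{tF},W_{SF}<0$. The bound $w\le1$ is immediate, and $\kappa a^2\le b^2$ follows from
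\[
0\le Q+w-2W_{SF}=a^{-2}-\kappa b^{-2}-(x-y)^2.
\]

For \eqref{LambdaBound}, write $\mathring Rh=h-(\tr h)g+\mathring Wh$. In the adapted frame, $\mathring W$ multiplies an off-diagonal entry $h_{ij}$ by $-W_{ij}$. It acts on the diagonal entries by the matrix $(W_{ij})$, which has zero diagonal and zero row sums. By \eqref{Traces},
\[
|W_{tF}|,\ |W_{SF}|\le\tfrac12(m-1)w.
\]
This bounds the eigenvalues on off-diagonal tensors from above by $\frac12(m-1)w$.

For the diagonal part, let $v_i=m$ in the directions of $\R^{k+1}$ and $v_i=2$ in those of $F_\kappa$. The signs found above and the vanishing of the row sums give
\[
\frac1{v_i}\sum_j|W_{ij}|v_j=
\begin{cases}
(m+2)|W_{iF}|&\text{if $e_i$ is tangent to }\R^{k+1},\\[2pt]
\frac12(m+2)(m-1)w&\text{if $e_i$ is tangent to }F_\kappa.
\end{cases}
\]
Hence the spectral radius of $(W_{ij})$ is at most $\frac12(m+2)(m-1)w$.
\end{proof}

By \eqref{ODE}, $\Delta\log b=n-(m-1)\kappa b^{-2}$. Since $y^2=1-w-\kappa b^{-2}$, for every $\sigma\in\R$ we obtain
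\begin{equation}\label{Powers}
-\frac{\Delta b^{-\sigma}}{b^{-\sigma}}=\sigma(n-\sigma)+\sigma^2w+\sigma(\sigma-m+1)\kappa b^{-2}.
\end{equation}

\begin{proposition}\label{Liouville}
Each triple $(\R^{k+1}\times F_\kappa,g_\kappa,1/b)$ has the Liouville property.
\end{proposition}

\begin{proof}
If $\kappa=1$ and $\sigma=3/2$, the right side of \eqref{Powers} equals
\begin{equation}\label{HypBarrier}
\tfrac32\big(n-\tfrac32\big)(1-b^{-2})+\tfrac32(k+1)b^{-2}\ge\tfrac94,
\end{equation}
and Lemma \ref{MaxPrinciple} applies. We may therefore assume $m\ge2$. By \eqref{Powers} and Lemma \ref{Curvature},
\begin{equation}\label{WeakBarrier}
-\frac{\Delta b^{-m}}{b^{-m}}-2\Lambda\ge mk-2-(m-2)w\ge m(k-1)\ge0.
\end{equation}

Let $Lh=0$ and $|h|\le Cb^{-3/2}$. By \eqref{NineFourths}, $b^{-3/2}$ is a strict barrier on $\{t\ge T\}$ for some $T$. By \eqref{WeakBarrier}, so is $b^{-m}+\eta b^{-3/2}$ for each $\eta>0$. Put $A=\sup_{t\le T}b^m|h|$. Applying Lemma \ref{MaxPrinciple} and letting $\eta\to0$, we get $|h|\le Ab^{-m}$ everywhere.

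Suppose $A>0$. After moving $h$ by isometries of $F_\kappa$ and passing to a limit, we may assume that $b^m|h|$ attains the value $A$. By \eqref{Kato}, \eqref{WeakBarrier} and the strong maximum principle, $|h|\equiv Ab^{-m}$ and equality holds in \eqref{Kato}. So $h/|h|$ is parallel and $\mathring Rh=\Lambda h$. The curvature operator is invertible for large $t$, so a parallel symmetric tensor is a multiple of $g_\kappa$. This gives $\Lambda=-n$, whereas $\Lambda\to1$ at infinity. Hence $A=0$.
\end{proof}

\section{Attaching a Handle: Proof of Theorem \ref{Surgery}}\label{Gluing}

\subsection{The Approximate Solution}

Put $k=n-m$ and write $g_+$ in the form \eqref{NormalForm}. Orthonormalize the framing of $S$. The normal exponential map then gives a coordinate $z\in\R^{k+1}$ near $S$ in which $\hat g=g_S+|dz|^2+O(|z|)$. Let $\rho=(r^2+|z|^2)^{1/2}$ on a small neighborhood $\{\rho<\rho_1\}$ of $S$ in $\overline M$. Extend $\rho$ smoothly, so that $\rho\ge\max(r,\rho_1)$ elsewhere, and set
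\[
\omega=r/\rho.
\]
With $\cosh t=1/\omega$ and $u=-\log\rho$, we have
\[
g_*:=\frac{dr^2+g_S+|dz|^2}{r^2}=dt^2+\sinh^2t\,g_{\Sph^k}+\cosh^2t\,(du^2+e^{2u}g_S).
\]
Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $\delta>0$, define
\[
G_\delta=\chi(\rho/\delta)\,g_*+\big(1-\chi(\rho/\delta)\big)g_+\qquad\text{on }\{\rho\ge\delta\}.
\]

Next we build the handle. Let $u_0=-\log\delta$. On $[u_0,u_0+3/\delta]$ define $f$ and $\kappa$ by
\[
f(u_0)=1/\delta,\qquad f'/f=\chi\big(\delta(u-u_0)\big),\qquad\kappa=(f'/f)^2.
\]
Near the left end $f=e^u$, and near the right end $f$ is a constant $f_1\ge1/\delta$. Fix a metric $g_D$ on the disc $D^m$ that is a product near the boundary and induces $g_S$ there. Attach $(D^m,f_1^2g_D)$ to the right end of the cylinder with metric $du^2+f^2g_S$, and set $\kappa=0$ and $f=f_1$ on it. Call the resulting disc $(F,g_F)$. If $m=1$, then $F$ is an interval and we set $\kappa\equiv1$ instead. On $\R^{k+1}\times F$ define
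\begin{equation}\label{Handle}
G_\delta=dt^2+a(t,\kappa)^2g_{\Sph^k}+b(t,\kappa)^2g_F,\qquad\omega=1/b(t,\kappa).
\end{equation}

The two pieces fit together smoothly along $\{\rho=\delta\}$ and form $M'$. By \eqref{NormalForm} and \eqref{Expansion}, $G_\delta$ is tame. Its conformal infinity agrees with $[g_+]_\infty$ on $\{\rho\ge2\delta\}$. To treat the two pieces together, we set $\rho=\delta$ on the handle, and $f=1/\rho$, $\kappa=1$, $w=0$ on $\{\rho<\rho_1\}\subset M$.

\begin{lemma}\label{Approx}
As $\delta\to0$, the triples $(M',G_\delta,\omega)$ satisfy \textup{(a)} and \textup{(b)} of Proposition \ref{Perturb}. Up to a constant factor in the weight, each pointed limit is the upper half-space with its height function, a model $(\R^{k+1}\times F_\kappa,g_\kappa,1/b)$, or $(M,g_+,r/\rho)$.
\end{lemma}

\begin{proof}
On $\{\delta\le\rho<\rho_1\}$ write $\overline g=r^2G_\delta=dr^2+\tilde g_r$. Since $\rho$ is even in $r$, we have $\partial_r\tilde g_r=0$ at $r=0$. Near a point $p$, dilate the coordinates by $1/\rho(p)$. The correspondingly rescaled $\overline g$ is then $O(\rho(p))$-close to a flat metric in $C^3$. The same bound holds after applying any number of the vector fields $r\partial_r$, $r\partial_i$. Now
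\[
\Ric_{G_\delta}+nG_\delta=\Ric_{\overline g}+r^{-1}\big((n-1)\nabla^2_{\overline g}r+(\Delta_{\overline g}r)\overline g\big),\qquad\nabla^2_{\overline g}r=\tfrac12\partial_r\tilde g_r.
\]
So on $\{\delta\le\rho\le2\delta\}$ this tensor and its covariant derivative have $G_\delta$-norm $O(\delta\omega^2)$. It vanishes for $\rho\ge2\delta$.

On a ball of fixed radius in $F$, the function $\kappa$ is $O(\delta)$-close to a constant, and $g_F$ is $O(\delta)$-close to the corresponding space form, in every $C^l$. Thus the Einstein error of \eqref{Handle} is $O(\delta)$ for $t\le1$. For $t\ge1$ we compare with the model through the level sets of $t$.
\begin{itemize}
\item Their principal curvatures are $x$ and $y$, so $\Ric(\partial_t,\partial_t)=-n$ exactly.
\item The tangential error is the difference between their intrinsic Ricci tensor and that in the model. By \eqref{Expansion}, it has norm $O(\delta e^{-2t})$.
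\item By the Codazzi equation, the mixed components are combinations of the tangential one-forms $dx$, $dy$ and $(x-y)\,d\log a$. These have norm $O(\delta e^{-3t})$.
\end{itemize}
The same bounds hold for derivatives. This proves (b).

These local descriptions also give (a) and identify the limits. Pass to a subsequence of base points $p_\delta$. If $\omega(p_\delta)\to0$, the limit is the half-space. If $\omega(p_\delta)$ is bounded below and $\rho(p_\delta)\to0$, then $f(p_\delta)\to\infty$ and the limit is a model. If both are bounded below, then $p_\delta$ stays in a compact subset of $M$, and the limit is $M$.
\end{proof}

\begin{lemma}\label{Laplacian}
Fix $\sigma\in\R$ and $\tau\in\{0,\frac{m-1}2\}$, and let $\psi=\omega^\sigma f^{-\tau}$. On $\{\rho<\rho_1\}$, for both $g_+$ and $G_\delta$,
\[
-\frac{\Delta\psi}{\psi}=\sigma(n-\sigma)+\sigma^2w+\big(\sigma(\sigma-m+1)+\tau(m-1-\tau)\big)\kappa\omega^2+O(\rho\,\omega^2),
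\]
uniformly in $\delta$.
\end{lemma}

\begin{proof}
On the handle, the $t$-derivatives contribute \eqref{Powers}. The Laplacian of the level set contributes
\[
b^{-2}\big(-f^\tau\Delta_{g_F}f^{-\tau}+O(\delta)\big)=\omega^2\big(\tau(m-1-\tau)\kappa+O(\delta)\big).
\]
For $g_*$ the same computation has no error term. Off the handle,
\[
\Delta=r^2\partial_r^2-(n-1)r\partial_r+\tfrac12r^2\tr(\tilde g_r^{-1}\partial_r\tilde g_r)\partial_r+r^2\Delta_{\tilde g_r},
\]
with $\tilde g_r=g_r$ in the case of $g_+$. Here $\tilde g_r-g_S-|dz|^2$ is $O(\rho)$, its tangential derivatives are $O(1)$, and $\partial_r\tilde g_r=O(r/\rho)$. As $\psi=r^\sigma\rho^{\tau-\sigma}$, we get $(\Delta-\Delta_{g_*})\psi=O(r^2/\rho)\psi=O(\rho\,\omega^2)\psi$.
\end{proof}

\subsection{The Einstein Metric}

\begin{proof}[Proof of Theorem \ref{Surgery}, existence]
By Proposition \ref{Perturb}, Proposition \ref{Liouville} and Lemma \ref{Approx}, it remains to prove the Liouville property for $(M,g_+,r/\rho)$.

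For small $r_0$, both $r^{3/2}$ and $\omega^{3/2}$ are strict barriers on $\{r\le r_0\}$. Indeed, $\Lambda\to1$ as $r\to0$. For $\omega^{3/2}$ near $S$, we use Lemma \ref{Laplacian} with $\tau=0$, together with \eqref{HypBarrier} and $\rho\,\omega^2\le r$. Away from $S$, the weight $\omega$ is a smooth defining function, as is $r$ everywhere, and we use \eqref{NineFourths}.

Let $Lh=0$ and $|h|\le C\omega^{3/2}$. By Lemma \ref{MaxPrinciple}, $|h|\le C'(r^{3/2}+\eta\,\omega^{3/2})$ on $\{r\le r_0\}$, with $C'$ independent of $\eta>0$. Hence $|h|\le C'r^{3/2}$. By (F1) and nondegeneracy, $h=0$.

For small $\delta$ we therefore obtain a nondegenerate PE metric
\begin{equation}\label{Solution}
g_+'=G_\delta+h_\delta,\qquad|h_\delta|\le o(1)\,\omega^{3/2},
\end{equation}
with the conformal infinity of $G_\delta$.
\end{proof}

\subsection{The Spectrum and the Yamabe Constant}

\begin{proof}[Proof of Theorem \ref{Surgery}, part $(1)$]
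Put $\N(v)=\int\omega(|\nabla v|^2+v^2)$. We prove $\E\ge c\N$ in three steps, with constants independent of $\delta$.

\emph{Step 1: near $S$ and on the handle.} Take $\tau=(m-1)/2$ in Lemma \ref{Laplacian}. The coefficient of $\kappa\omega^2$ becomes $(\sigma-\tau)^2$, which for $\sigma=n/2$ is $(k+1)^2/4\ge1$. Set
\[
e=w+\kappa\omega^2\ge0,\qquad\eta=(n/2+1)^{-2},\qquad\psi_0=\omega^{n/2}f^{-\tau},\qquad\psi=(1-\eta\omega)\psi_0.
\]
Using the lemma with $\sigma=n/2$ and $\sigma=n/2+1$, we get
\[
\Big(-\Delta-\frac{n^2}4\Big)\psi\ge\big(e+\eta\omega-\omega e-C\rho\,\omega^2\big)\psi_0\ge\frac\eta2\,\omega\psi
\]
on $\{\rho<\rho_0\}$, for a fixed small $\rho_0$. For $v$ supported in this set, integration by parts gives
\[
\E(v)\ge\int|\nabla v-v\nabla\log\psi|^2+\frac\eta2\int\omega v^2\ge c\N(v),
\]
because $|\nabla\log\psi|$ is bounded and $\omega\le1$. This holds for both $g_+$ and $G_\delta$.

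\emph{Step 2: on $M$.} If $\chi_1^2+\chi_2^2=1$, then
\begin{equation}\label{IMS}
\sum_i\E(\chi_iv)=\E(v)+\int v^2\sum_i|\nabla\chi_i|^2,\qquad\sum_i\N(\chi_iv)\ge\N(v).
\end{equation}
Choose $\chi_1,\chi_2$ to be fixed functions of $\rho$, supported in $\{\rho<\rho_0\}$ and $\{\rho>\rho_0/2\}$ respectively. Then $|\nabla\chi_i|\le Cr$, and $\omega\le Cr$ on the support of $\chi_2$. By Step 1 and \eqref{Hardy},
\[
c\N(v)\le\E(v)+C\int r^2v^2\le C'\E(v)\qquad\text{for all }v\in C_c^\infty(M).
\]

\emph{Step 3: on $M'$.} Since $|\nabla\log\rho|\le C\omega$, we can instead choose $\chi_1,\chi_2$ supported in $\{\rho<\rho_0\}$ and $\{\rho>2\delta\}$, with $|\nabla\chi_i|\le C\omega/|\log\delta|$. Apply Step 1 to $\chi_1v$ and Step 2 to $\chi_2v$. For small $\delta$ the cutoff term in \eqref{IMS} is absorbed, so $\E\ge c\N$ on $(M',G_\delta)$.

By \eqref{Solution}, passing from $G_\delta$ to $g_+'$ changes $\E(v)$ by at most $o(1)\N(v)$. As $\omega$ is comparable to a defining function on $M'$, the metric $g_+'$ is subcritical.
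\end{proof}

\begin{proof}[Proof of Theorem \ref{Surgery}, part $(2)$]
Now $k\ge2$. Use the boundary metrics induced by $\omega^2g_+$ on $\Sigma\setminus S$ and by $\omega^2G_\delta$ on $\partial M'$. On $\{\rho<\rho_1\}$ they are locally $O(\rho)$-close in $C^2$ to $\ell^{-1}g_{\Sph^k}+g_{F_\kappa}$, where $\ell=b_0^2/a_0^2$. The number $\ell$ has a positive lower bound, and $\ell\ge\kappa$ by Lemma \ref{Curvature}.

Let $\square=-\Delta+\frac{n-2}{4(n-1)}R$ be the conformal Laplacian, and let $\zeta=f^{-(m-1)/2}$. Then
\begin{align*}
\frac{\square\zeta}{\zeta}&=\frac{(m-1)^2}4\kappa+\frac{n-2}{4(n-1)}\big(k(k-1)\ell-m(m-1)\kappa\big)+O(\rho)\\
&=\frac{(k-1)^2}4\kappa+\frac{(n-2)k(k-1)}{4(n-1)}(\ell-\kappa)+O(\rho).
\end{align*}
For small $\rho_0$, this has a positive lower bound on $\{\rho<\rho_0\}$. So $\int v\square v\ge c\int v^2$ for $v$ supported there.

On $\Sigma\setminus S$, conformal invariance and the positivity of the Yamabe constant give $\int v\square v\ge c\int_{\{\rho\ge\rho_0/2\}}v^2$ for all compactly supported $v$. Steps 2 and 3 above now apply with $\int v\square v$ and $\int v^2$ in place of $\E$ and $\N$. They show that $\square$ is positive on $\partial M'$ for small $\delta$.
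\end{proof}

\section{Topology: Proof of Theorem \ref{Main} and Theorem \ref{Handlebodies}}\label{Topology}

\begin{proof}[Proof of Theorem \ref{Handlebodies}]
Since $\overline M$ is connected, we may assume that it has a single $0$-handle. Give this handle the hyperbolic metric, which is nondegenerate \cite{GL} and has positive Yamabe type at infinity. It is also subcritical. To see this, let $d$ be the distance to a point and put $\omega=1/\cosh d$. Then
\[
-\Delta\omega^\sigma=\big(\sigma(n-\sigma)+\sigma(\sigma+1)\omega^2\big)\omega^\sigma,
\]
so the argument of Step 1 applies to $\psi=(1-\eta\omega)\omega^{n/2}$ with $\eta$ small.

Now attach the remaining handles one at a time by Theorem \ref{Surgery}. The statement on the Cheeger constant follows from the theorem of \cite{HMR} quoted in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The implication $(1)\Rightarrow(2)$ holds because $n^2/4>n-1$.

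For $(2)\Rightarrow(3)$ we use a theorem of Li--Wang \cite{LW}: a complete manifold of dimension $n+1\geq3$ with $\Ric\ge-n$ and $\lambda_{1,2}>n-1$ has only one end of infinite volume. Let $\Sigma_0$ be a component of $\Sigma$. As in \cite{WY}, pass to the cover of $\overline M$ that corresponds to the image of $\pi_1(\Sigma_0)$. Positive solutions of $-\Delta v=\lambda_{1,2}(M)v$ lift, so $\lambda_{1,2}$ does not decrease. One boundary component of the cover is a copy of $\Sigma_0$, and its collar is an end of infinite volume. Any other boundary component would produce a second such end. Hence $\Sigma=\Sigma_0$ and the cover is trivial. This argument is valid for all $n\geq3$.

Finally, (3) says that the pair $(\overline M,\Sigma)$ is $1$-connected. In dimension $n+1\ge5$, handle trading \cite{Wall} then gives a handle decomposition relative to $\Sigma$ without handles of index $0$ or $1$. The dual decomposition has indices at most $n-1$, and Theorem \ref{Handlebodies} gives (1).
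\end{proof}

\begin{proof}[Proof of Corollary \ref{Boundaries}]
If $\Sigma$ bounds such a PE manifold, then \eqref{Top} holds. Every loop in $\overline M$ is then homotopic into the orientable boundary, so $\overline M$ is orientable.

Conversely, let $\Sigma$ bound a compact orientable manifold. If $n\ge4$, surgery on interior circles makes this manifold simply connected, and Theorem \ref{Main} applies. If $n=3$, the Lickorish--Wallace theorem \cite{Lick} shows that $\Sigma$ bounds a $4$-ball with $2$-handles attached, and Theorem \ref{Handlebodies} applies.
\end{proof}

\section{Examples: Proof of Theorem \ref{Circle} and Theorem \ref{TwoFillings}}\label{Examples}

\subsection{Fillings without Eigenvalues}

\begin{proof}[Proof of Theorem \ref{Circle}]
After a conformal change, $\hat g=\vartheta^2+g_B$, where $\vartheta$ is a connection form of period $2\pi$ and $g_B$ is a metric on $B=\Sigma/\Sph^1$. The form $j\vartheta$ descends to a connection form on $\Sigma/\Z_j$. Take $a,b$ from \eqref{Model} with $k=1$ and $\kappa=0$. On the associated plane bundle, set
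\[
G_j=dt^2+a^2(j\vartheta)^2+b^2g_F,\qquad g_F=(ja_0/b_0)^2g_B,\qquad\omega=1/b.
\]
This metric is smooth and tame, and its conformal infinity is $[\hat g]$.

On $g_F$-balls of fixed radius, $g_F$ is $O(1/j)$-close to a flat metric. The curvature $j\,d\vartheta$ has size $O(1/j)$, so $j\vartheta=d\theta+O(1/j)$ in a suitable trivialization. These estimates hold in every $C^l$. As in Lemma \ref{Approx}, the Einstein error is $O(\omega^2/j)$, and the pointed limits are the half-space and the model with $\kappa=0$. Propositions \ref{Perturb} and \ref{Liouville} give a PE metric $G_j+h_j$ with $|h_j|\le o(1)\omega^{3/2}$.

Formula \eqref{Powers} holds exactly for $G_j$. So Step 1, with $f=1$, gives $\E\ge c\N$ on the whole manifold, uniformly in $j$. As before, this inequality passes to $G_j+h_j$.
\end{proof}

\subsection{Fillings with an Eigenvalue}

Let $(t,\theta)$ be polar coordinates on $\R^2$, and let $\xi_1,\dots,\xi_{n-1}$ be angular coordinates on $T^{n-1}$. Put $\sigma_1+i\sigma_2=e^{i\theta}(d\xi_1+i\,d\xi_2)$. Consider the $T^{n-1}$-invariant metrics
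\begin{equation}\label{Helical}
g=dt^2+a(t)^2d\theta^2+b(t)^2\Big(e^{2\phi(t)}\sigma_1^2+e^{-2\phi(t)}\sigma_2^2+\sum_{i=3}^{n-1}d\xi_i^2\Big).
\end{equation}
The level sets of $t$ have principal curvatures $x_{1,2}=b'/b\pm\phi'$, $x_i=b'/b$ for $3\le i<n$, and $x_n=a'/a$. Set $\ell_{1,2}=e^{\pm2\phi}/a$. The eigenvalues of their intrinsic Ricci tensor, in the same frame, are
\[
R_1=-R_2=\tfrac12(\ell_1^2-\ell_2^2)=\frac{\sinh4\phi}{a^2},\qquad R_n=-\tfrac12(\ell_1-\ell_2)^2,
\]
and $R_i=0$ otherwise. With $V=ab^{n-1}$ and $H=\sum x_i$, the equation $\Ric=-\mu g$ becomes
\begin{equation}\label{HelicalODE}
(Vx_i)'=V(\mu+R_i),\qquad H'+\sum x_i^2=\mu.
\end{equation}
By Appendix \ref{Local}, for each $p,\mu\ge0$ there is a local solution with
\[
a=t+O(t^3),\qquad b=1+O(t^2),\qquad\phi=pt^2+O(t^4).
\]
It is smooth across $t=0$ and depends continuously on $(p,\mu)$. If $p>0$, the equation $(V\phi')'=VR_1$ shows that $\phi$ is positive and increasing.

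\begin{lemma}\label{Global}
The set of $(p,\mu)$ whose solution exists for all $t\ge0$ is closed. It does not contain $(p,n)$ for large $p$.
\end{lemma}

\begin{proof}
Since $H'\le\mu-H^2/n$, a global solution has $H\ge-\sqrt{n\mu}$. Hence
\begin{equation}\label{L2}
\int_{t_0}^T\sum x_i^2\,dt\le H(t_0)+\sqrt{n\mu}+\mu T.
\end{equation}
This bounds $\log a$, $\log b$ and $\phi$ on $[t_0,T]$, and then \eqref{HelicalODE} bounds each $x_i$. For small fixed $t_0$, these bounds are locally uniform in $(p,\mu)$. This proves closedness.

The solution with parameters $(p,n)$ is a rescaling of the one with parameters $(1,n/p)$. So it suffices to show that the solution for $(1,0)$ is not global. In that case $b\equiv1$ and $a''=R_na\le0$, so $a\le t$. If the solution were global, the variable $s=\int_1^tdt/a$ would tend to infinity. But $\phi_{ss}=\sinh4\phi$ with $\phi,\phi_s>0$, so $\phi$ blows up at a finite value of $s$.
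\end{proof}

\begin{proposition}\label{Eigenvalue}
For $\mu=n$ and some $p>0$, the metric \eqref{Helical} is PE and has $\lambda_{1,2}<n^2/4$.
\end{proposition}

\begin{proof}
The variables $x_i,\ell_1,\ell_2$ satisfy the autonomous system
\[
x_i'=n+R_i-Hx_i,\qquad\ell_1'=(x_1-x_2-x_n)\ell_1,\qquad\ell_2'=(x_2-x_1-x_n)\ell_2.
\]
It has a sink at $x_i=1$, $\ell_1=\ell_2=0$. Let $I$ be the set of $p\ge0$ whose solution converges to this sink. Then $I$ is open in $[0,\infty)$, and by Appendix \ref{Sink} and (F2) its metrics are PE. It contains $p=0$, which gives the model with $k=1$ and $\kappa=0$. That metric has $\lambda_{1,2}=n^2/4$ by \eqref{Powers}.

Suppose that $\lambda_{1,2}=n^2/4$ for all $p\in I$. We show that $I$ is closed, which contradicts Lemma \ref{Global}. Let $p>0$ lie in the closure of $I$. Its metric is complete by that lemma, and it has $\lambda_{1,2}\ge n^2/4$ by local convergence. Therefore
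\[
\limsup_{T\to\infty}\frac1T\int_1^TH\,dt=\limsup_{T\to\infty}\frac{\log V(T)}T\ge n,
\]
since otherwise $e^{-\sigma t}$ would be an admissible test function for some $0<\sigma<n/2$. Together with \eqref{L2}, this gives
\[
\liminf_{T\to\infty}\frac1T\int_1^T\sum(x_i-1)^2\,dt\le n-2n+n=0.
\]
So all the $x_i$ tend to $1$ along some sequence $t_j\to\infty$. By \eqref{HelicalODE}, $H^2-\sum x_i^2=n(n-1)+R_n$, so $\ell_1-\ell_2\to0$ along this sequence. Since $\ell_1/\ell_2=e^{4\phi}\ge e^{4\phi(1)}>1$, both $\ell_1$ and $\ell_2$ tend to zero along it. The solution thus enters the basin of the sink, and $p\in I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TwoFillings}]
Take the metric of Proposition \ref{Eigenvalue}. The $\xi_1$-circle acts freely and isometrically on it, and on an invariant representative of its conformal infinity. The quotient by $\Z_j$ is again a PE metric on $\R^2\times T^{n-1}$. It still has $\lambda_{1,2}<n^2/4$, because the first eigenfunction is invariant.

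For large $j$, Theorem \ref{Circle} gives a second PE filling of the same conformal infinity, with $\lambda_{1,2}=n^2/4$. The circle bundle is trivial, so this filling is also diffeomorphic to $\R^2\times T^{n-1}$.
\end{proof}

\section{Appendix}

\subsection{Solving the Equations near $t=0$}\label{Local}

Write $a=te^A$ and $b=e^B$. The last two equations in \eqref{ODE} are
\begin{align*}
B''+\tfrac ktB'&=n-(m-1)\kappa e^{-2B}-kA'B'-mB'^2,\\
A''+\tfrac2tA'&=\tfrac1k\big(n-mB''-mB'^2\big)-A'^2.
\end{align*}
With $\phi=t^2\Phi$, the first group of equations in \eqref{HelicalODE} is
\begin{align*}
B''+\tfrac1tB'&=\mu-A'B'-(n-1)B'^2,\\
A''+\tfrac2tA'&=\mu-(n-1)B'\big(\tfrac1t+A'\big)-A'^2-2t^{-2}e^{-2A}\sinh^2(2t^2\Phi),\\
\Phi''+\tfrac5t\Phi'&=t^{-4}\big(e^{-2A}\sinh(4t^2\Phi)-4t^2\Phi\big)-\big(A'+(n-1)B'\big)\big(\tfrac2t\Phi+\Phi'\big).
\end{align*}
The initial values are $A(0)=B(0)=0$ and $\Phi(0)=p$.

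An even solution of $u''+(d/t)u'=G$ satisfies $u'(t)=t\int_0^1s^dG(st)\,ds$. So $u''$, $u'/t$ and $(u-u(0))/t^2$ are bounded by a multiple of $\sup|G|$. Take the right sides $G$ as unknowns, in the space of bounded even holomorphic functions on a small disc. In the order listed, each right side depends on the earlier unknowns with bounded Lipschitz constant. It depends on the remaining ones with a Lipschitz constant that tends to zero with the radius. Each system is therefore a contraction for a suitably weighted sum of sup norms. Its solution is even and analytic in $t$, and analytic in the parameters.

Evenness makes the metrics smooth across $t=0$. For \eqref{Helical}, we also use
\[
t^2(\sigma_1^2-\sigma_2^2)=\operatorname{Re}\big((te^{i\theta})^2(d\xi_1+i\,d\xi_2)^2\big).
\]
In each case one component $E$ of the Einstein error has not been used. By the contracted Bianchi identity, $a^2E$ is constant in the first case and $V^2E$ is constant in the second. Both constants vanish at $t=0$, so $E=0$.

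\subsection{Expansions at Infinity}\label{Sink}

Let $X$ be the vector of principal curvatures minus $1$. Let $Y=(1/a,1/b)$ for \eqref{ODE}, and $Y=(\ell_1,\ell_2)$ for \eqref{HelicalODE} with $\mu=n$. Both systems take the form
\[
X'=-DX+q_1(X)+q_2(Y),\qquad Y_i'=-\big(1+l_i(X)\big)Y_i.
\]
Here $D$ is diagonalizable with eigenvalues $n$ and $2n$, the $q_i$ are quadratic, and the $l_i$ are linear.

A solution tending to zero does so exponentially. The second equation then gives $Y=O(e^{-t})$, and the first gives $X=O(e^{-2t})$. Substituting once more, and using $n>5/2$, we get
\[
Y=e^{-t}\big(Y_0+O(e^{-2t})\big),\qquad X=e^{-2t}(D-2)^{-1}q_2(Y_0)+O(e^{-5t/2}).
\]
Since the origin is a sink, these estimates are locally uniform in the parameters. Derivatives in the parameters solve the differentiated systems, whose linear parts converge exponentially to the same limit. The same two substitutions apply to them, by induction on the order. Derivatives in $t$ are read off from the equations. Integrating $X$ gives \eqref{Expansion}, and shows in both cases that the metric has the expansion required for tameness.

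\end{document}
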